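# A superlinear lower bound for real sums-of-squares formulas

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every identity $(x_1^2+\dots+x_r^2)(y_1^2+\dots+y_s^2)=f_1^2+\dots+f_N^2$ with real bilinear forms $f_z$ has $N\ge \frac14(rs)^{8/13}$. For $r=s=n$ this gives $N\ge\frac14n^{16/13}$. The best previous lower bounds were $(2-o(1))n$ for real coefficients and $\Omega(n^{6/5})$ for integer coefficients.

## 1. Introduction

A *sums-of-squares formula of size $[r,s,N]$* over a commutative ring $R$ is an identity
$$
(x_1^2+\dots+x_r^2)(y_1^2+\dots+y_s^2)=f_1(x,y)^2+\dots+f_N(x,y)^2 \tag{1}
$$
in which the $f_z$ are bilinear forms over $R$. Over $\mathbb R$ it is the same as a bilinear map $f:\mathbb R^r\times\mathbb R^s\to\mathbb R^N$ with $|f(x,y)|=|x||y|$. The problem of finding the possible sizes goes back to Hurwitz [6]; see [9] for its history.

Let $N_R(n)$ be the least $N$ for which a formula of size $[n,n,N]$ exists over $R$. To our knowledge, the following describes the state of the art on its growth.

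* The Hurwitz–Radon formulas give $N_{\mathbb R}(n)\le N_{\mathbb Z}(n)=O(n^2/\log n)$.
* Over $\mathbb R$, the best asymptotic lower bound is $N_{\mathbb R}(n)\ge(2-o(1))n$. It comes from topology (James [7]; see also Lam [8] and the account in [5]). Arguments that use only the nonsingularity of $f$ cannot give more than $2n-1$, because polynomial multiplication is nonsingular.
* Over $\mathbb Z$, where the problem is combinatorial, Hrubeš, Wigderson and Yehudayoff [5] proved $N_{\mathbb Z}(n)=\Omega(n^{6/5})$. Whether $N_{\mathbb R}(n)\ge n^{1+\varepsilon}$ for some $\varepsilon>0$ and all large $n$ remained open. It was not even known whether $N_{\mathbb R}(n)/n$ is unbounded.

We answer both questions affirmatively, with an exponent that also improves the integer bound.

**Theorem 1.** *Every real sums-of-squares formula of size $[r,s,N]$ satisfies $N\ge\frac14(rs)^{8/13}$. In particular, for all $n\geq1$,*
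$$
N_{\mathbb Z}(n)\ \ge\ N_{\mathbb Q}(n)\ \ge\ N_{\mathbb R}(n)\ \ge\ \tfrac14\,n^{16/13}.
$$

### Method

Our starting point is the approach of Ge, Jia and Zhao [2] to isoparametric quartics. They encode a sum-of-squares representation as a positive semidefinite block matrix $B$ with identity diagonal blocks and skew-symmetric off-diagonal blocks. They then obtain obstructions by playing positivity against skew-symmetry [2, §§3 and 5]. In their setting a Clifford system makes certain blocks orthogonal, and positivity then forces exact multiplicative relations between blocks.

A general formula (1) has a Gram matrix of the same shape, but no off-diagonal block need be orthogonal. We therefore play positivity against skew-symmetry in the tensor cube $B^{\otimes3}$. On certain product vectors, skew-symmetry makes the cubic part of $B^{\otimes3}$ vanish. Positivity turns this into an inequality (Lemma 5), which we apply twice.

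Call a real symmetric matrix $B$ on $\mathbb R^r\otimes\mathbb R^s$ *admissible* if
$$
B\succeq0\qquad\text{and}\qquad \langle x\otimes y,\,B(x\otimes y)\rangle=|x|^2|y|^2\quad\text{for all }x,y .
$$

**Theorem 2.** *Every admissible matrix satisfies $\operatorname{tr}B^2\le4(rs)^{18/13}$.*

Theorem 1 follows quickly from Theorem 2. The proof uses only the Cauchy–Schwarz inequality, the singular value decomposition and Hölder's inequality for Schatten norms.

## 2. Preliminaries

All vectors and matrices are real, and $d=rs$. The indices $i,j,k$ range over $\{1,\dots,r\}$, and $a,b,c$ range over $\{1,\dots,s\}$.

We write $\langle M,M'\rangle=\operatorname{tr}(M^TM')$. The Schatten norm $\|M\|_p$ is the $\ell^p$ norm of the singular values of $M$. Thus $\|M\|_2$ is the Frobenius norm and $\|M\|_\infty$ is the operator norm.

For a matrix $M=(M_{ia,jb})$ on $\mathbb R^r\otimes\mathbb R^s$, define
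$$
M^\Gamma_{ia,jb}=M_{ja,ib},\qquad \widehat M_{ij,ab}=M_{ia,jb},
$$
$$
(\operatorname{tr}_2M)_{ij}=\sum_aM_{ia,ja},\qquad (\operatorname{tr}_1M)_{ab}=\sum_iM_{ia,ib}.
$$
These are the partial transpose, the realignment (an $r^2\times s^2$ matrix) and the partial traces, as used in quantum information theory; see for example [1]. The involution $\Gamma$ preserves inner products and takes symmetric matrices to symmetric matrices. Also $\|\widehat M\|_2=\|M\|_2$. Put
$$
m(M)=\big(\|\operatorname{tr}_1M\|_\infty\,\|\operatorname{tr}_2M\|_\infty\big)^{1/2}.
$$
We use the same notation when the two tensor factors have other dimensions.

**Lemma 3.** *Let $M\succeq0$.*

*(a) We have $\|\widehat M\|_\infty\le m(M)$.*

*(b) If $M\preceq M'$, then $\|\widehat M\|_4\le\|\widehat{M'}\|_4$.*

*Proof.* (a) The norm $\|\widehat M\|_\infty$ is the maximum of $\langle M,U\otimes V\rangle$ over square matrices with $\|U\|_2=\|V\|_2=1$. For such $U,V$,
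$$
\begin{aligned}
\langle M,U\otimes V\rangle&=\big\langle (U^T\otimes I)M^{1/2},\,(I\otimes V)M^{1/2}\big\rangle\\
&\le\langle\operatorname{tr}_2M,UU^T\rangle^{1/2}\,\langle\operatorname{tr}_1M,V^TV\rangle^{1/2}\le m(M).
\end{aligned}
$$

(b) Write $M=\sum_z\ell_z\ell_z^T$, and view each vector $\ell_z$ as an $r\times s$ matrix $L_z$. Then $\widehat M=\sum_zL_z\otimes L_z$, so
$$
\|\widehat M\|_4^4=\sum_{z_1,z_2,z_3,z_4}\big(\operatorname{tr}L_{z_1}L_{z_2}^TL_{z_3}L_{z_4}^T\big)^2 .
$$
Since $M'-M\succeq0$, we obtain such a decomposition of $M'$ by adding more vectors $\ell_z$. This only adds nonnegative terms to the sum. ∎

From now on $B$ is admissible. Polarizing its defining identity in $x$ and in $y$ gives
$$
B+B^\Gamma=2I. \tag{2}
$$
So the symmetric matrix $K=B-I$ satisfies
$$
K_{ia,jb}=-K_{ja,ib}=-K_{ib,ja}. \tag{3}
$$
In particular,
$$
B_{ia,ja}=\delta_{ij},\quad B_{ia,ib}=\delta_{ab},\quad \operatorname{tr}_2B=sI_r,\quad\operatorname{tr}_1B=rI_s,\quad\operatorname{tr}B=d. \tag{4}
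$$

We will compare three parameters of $B$:
$$
\lambda=\frac{\|B\|_2^2}{d},\qquad \nu=\frac{\|\widehat B\|_4^4}{d^2},\qquad
h=\max_{\|U\|_2=\|V\|_2=1}\big\|B^{1/2}(U\otimes V)B^{1/2}\big\|_2^2 .
$$
Here $U$ is $r\times r$ and $V$ is $s\times s$. Theorem 2 says that $\lambda\le4d^{5/13}$. Section 4 bounds $\nu$ in terms of $h$, and Section 5 bounds $\lambda$ in terms of $\nu$ and $d$. Section 6 shows that we may assume $h\le2\lambda$.

**Lemma 4.** *Every symmetric matrix $G$ on $\mathbb R^r\otimes\mathbb R^s$ satisfies*
$$
-\operatorname{tr}(G^2B^\Gamma)\ \ge\ \frac{\langle G,B\rangle^2}{d}-2\|G\|_2^2 .
$$

*Proof.* By (2), the left side equals $\operatorname{tr}(G^2B)-2\|G\|_2^2$. By Cauchy–Schwarz and (4),
$$
\langle G,B\rangle^2=\langle GB^{1/2},B^{1/2}\rangle^2\le d\operatorname{tr}(G^2B).\qquad∎
$$

## 3. An inequality for the tensor cube

Index the coordinates of $(\mathbb R^r\otimes\mathbb R^s)^{\otimes3}$ by $(i_1a_1,\,i_2a_2,\,i_3a_3)$. For $u=1,2,3$, let $B_u$ and $K_u$ denote $B$ and $K$ acting on the $u$-th factor.

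A *splitting* is a choice, for each $u$, of one of the two indices $i_u,a_u$. We call the chosen index $p_u$ and the other one $q_u$.

Fix a splitting and two real arrays $\psi(p_1,p_2,p_3;k)$ and $\varphi(q_1,q_2,q_3;b)$. For each pair $(k,b)$, let $w_{kb}\in(\mathbb R^r\otimes\mathbb R^s)^{\otimes3}$ be the vector with coordinates $\psi(p;k)\varphi(q;b)$. Define
$$
S=\sum\psi(p;k)\,\varphi(q;b)\;B_{i_1a_1,\,jb}\;B_{i_2a_2,\,jc}\;B_{i_3a_3,\,kc}, \tag{5}
$$
where the sum runs over all ten indices $i_1,a_1,i_2,a_2,i_3,a_3,j,k,b,c$. For $1\le u<v\le3$, define
$$
Q_{uv}=\sum_{k,b}\langle w_{kb},B_uB_v\,w_{kb}\rangle .
$$

**Lemma 5.** *For every splitting and all $\psi,\varphi$,*
$$
S^2\le d^2\,(Q_{12}+Q_{13}+Q_{23}).
$$

*Proof.* Fix $k,b$ and put $w=w_{kb}$. Let $A=A_1\otimes A_2\otimes A_3$, where each $A_u$ is $I$ or $K$. Then
$$
\langle w,Aw\rangle=\sum_{p,q,p',q'}\psi(p;k)\psi(p';k)\,\varphi(q;b)\varphi(q';b)\prod_{u=1}^3(A_u)_{i_ua_u,\,i'_ua'_u}.
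$$
Interchange the summation variables $p$ and $p'$. This leaves the product of the $\psi$'s and $\varphi$'s unchanged, as well as every entry of $I$. By (3), it changes the sign of every entry of $K$. Hence the sum vanishes when an odd number of the $A_u$ equal $K$.

Expanding $B_u=I+K_u$ therefore gives
$$
\langle w,B_uB_vw\rangle=|w|^2+\langle w,K_uK_vw\rangle
$$
and
$$
\langle w,B^{\otimes3}w\rangle=|w|^2+\sum_{u<v}\langle w,K_uK_vw\rangle
=\sum_{u<v}\langle w,B_uB_vw\rangle-2|w|^2 .
$$
Summing over $k$ and $b$, we get
$$
\sum_{k,b}\langle w_{kb},B^{\otimes3}w_{kb}\rangle\le Q_{12}+Q_{13}+Q_{23}. \tag{6}
$$

Let $e_{ia}$ be the standard basis of $\mathbb R^r\otimes\mathbb R^s$, and put
$$
z_{kb}=\sum_{j,c}e_{jb}\otimes e_{jc}\otimes e_{kc}.
$$
Then $S=\sum_{k,b}\langle w_{kb},B^{\otimes3}z_{kb}\rangle$. By (4),
$$
\langle z_{kb},B^{\otimes3}z_{kb}\rangle=\sum_{j,c,j',c'}B_{jb,j'b}\,B_{jc,j'c'}\,B_{kc,kc'}=\sum_{j,c}B_{jc,jc}=d .
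$$
There are $d$ pairs $(k,b)$. Since $B^{\otimes3}\succeq0$, Cauchy–Schwarz gives
$$
S^2\le d^2\sum_{k,b}\langle w_{kb},B^{\otimes3}w_{kb}\rangle .
$$
Now apply (6). ∎

To estimate $Q_{uv}$, view $\psi$ as a matrix $\Psi$ with rows indexed by $(p_u,p_v)$ and columns indexed by its other two arguments. Put $\rho_{uv}=\Psi\Psi^T$. Define $\sigma_{uv}$ in the same way from $\varphi$ and $(q_u,q_v)$. Both matrices are positive semidefinite. We write $|\psi|$ and $|\varphi|$ for the Euclidean norms of the arrays.

**Lemma 6.** *(a) If $(p_1,p_2,p_3)=(i_1,i_2,i_3)$, then $Q_{uv}\le h\,|\psi|^2|\varphi|^2$.*

*(b) For every splitting,*
$$
Q_{uv}\le d\sqrt\nu\;\min\big\{\|\rho_{uv}\|_2\,m(\sigma_{uv}),\ \ \|\sigma_{uv}\|_2\,m(\rho_{uv})\big\}.
$$

*Proof.* (a) Fix $k$, $b$ and the two indices of the factor other than $u$ and $v$. Then $\psi$ becomes a matrix $U=(U_{i_ui_v})$, and $\varphi$ becomes a matrix $V=(V_{a_ua_v})$. With $W=U\otimes V$, the contribution of these fixed indices to $Q_{uv}$ is
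$$
\operatorname{tr}(W^TBWB)=\|B^{1/2}WB^{1/2}\|_2^2\le h\,\|U\|_2^2\|V\|_2^2 .
$$
Summing over the fixed indices proves (a).

(b) Write $\rho=\rho_{uv}$ and $\sigma=\sigma_{uv}$. By the definitions,
$$
Q_{uv}=\sum\rho_{p_up_v,\,p'_up'_v}\;\sigma_{q_uq_v,\,q'_uq'_v}\;B_{i_ua_u,\,i'_ua'_u}\;B_{i_va_v,\,i'_va'_v}
=\operatorname{tr}\big(\widehat\rho^{\,T}C_u\,\widehat\sigma\,C_v^T\big).
$$
Here $C_u=\widehat B$ if $p_u=i_u$, and $C_u=\widehat B^{\,T}$ if $p_u=a_u$; the matrix $C_v$ is defined likewise. Hölder's inequality with exponents $2,4,\infty,4$, together with Lemma 3(a), gives
$$
Q_{uv}\le\|\rho\|_2\,\|\widehat B\|_4^2\,m(\sigma)=d\sqrt\nu\,\|\rho\|_2\,m(\sigma).
$$
The exponents $\infty,4,2,4$ give the other bound. ∎

## 4. First application: the singular values of $\widehat B$

**Proposition 7.** *Every admissible matrix satisfies $\nu\le3+\sqrt{3h}$.*

*Proof.* The singular value decomposition of $\widehat K$ gives
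$$
B=I_r\otimes I_s+\sum_\alpha\mu_\alpha\,X_\alpha\otimes Y_\alpha,\qquad\mu_\alpha>0,
$$
where $(X_\alpha)$ and $(Y_\alpha)$ are orthonormal families of $r\times r$ and $s\times s$ matrices.

By (3), every column and every row of $\widehat K$ is skew-symmetric when viewed as a square matrix. So all $X_\alpha$ and $Y_\alpha$ are skew-symmetric, and hence orthogonal to the identity matrices. The nonzero singular values of $\widehat B$ are therefore $\sqrt d$ and the $\mu_\alpha$. Lemma 3(a) and (4) give $\mu_\alpha^2\le d$. Put
$$
\omega=\sum_\alpha\mu_\alpha^4=d^2(\nu-1).
$$
We may assume $\omega>0$.

Use the splitting $p=(i_1,i_2,i_3)$, $q=(a_1,a_2,a_3)$ and the arrays
$$
\psi(i_1,i_2,i_3;k)=\sum_\alpha\mu_\alpha^2\,(X_\alpha)_{i_1i_2}(X_\alpha)_{i_3k},
$$
$$
\varphi(a_1,a_2,a_3;b)=\sum_\alpha\mu_\alpha^2\,(Y_\alpha)_{a_1b}(Y_\alpha)_{a_3a_2}.
$$
Then $|\psi|^2=|\varphi|^2=\omega$. Lemmas 5 and 6(a) give
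$$
|S|\le d\,\omega\sqrt{3h}. \tag{7}
$$

To evaluate $S$, let $G=\sum_\alpha\mu_\alpha^3X_\alpha\otimes Y_\alpha$. This matrix is symmetric, because each $X_\alpha$ and $Y_\alpha$ is skew-symmetric. By orthonormality,
$$
\sum_{i_3,k}\psi(i_1,i_2,i_3;k)\,B_{i_3a_3,\,kc}=G_{i_1a_3,\,i_2c},
$$
$$
\sum_{a_1,b}\varphi(a_1,a_2,a_3;b)\,B_{i_1a_1,\,jb}=G_{i_1a_3,\,ja_2}.
$$
Substitute these into (5) and sum over $i_1,a_3$. The result is
$$
S=\sum_{i_2,c,j,a_2}(G^2)_{i_2c,\,ja_2}\,B_{i_2a_2,\,jc}=\operatorname{tr}(G^2B^\Gamma). \tag{8}
$$

We have $\langle G,B\rangle=\omega$ and $\|G\|_2^2=\sum_\alpha\mu_\alpha^6\le d\omega$. Lemma 4 and (7) now give
$$
\frac{\omega^2}{d}-2d\omega\le d\,\omega\sqrt{3h}.
$$
Dividing by $d\omega$ yields $\nu-3\le\sqrt{3h}$. ∎

## 5. Second application: the large eigenvalues of $B$

**Proposition 8.** *Let $B$ be admissible with $\lambda\ge8$, and put $t=\lambda/2$. Then*
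$$
\frac{t^4}{4}\ \le\ \frac{2d^2\sqrt\nu}{t^{3/2}}+\frac{d^{5/2}\,\nu}{t^3}.
$$

*Proof.* Let $P$ be the orthogonal projection onto the span of the eigenvectors of $B$ with eigenvalue at least $t$. Then $0\preceq P\preceq B/t$. By (4) and Lemma 3(b),
$$
\|P\|_2^2=\operatorname{tr}P\le\frac dt,\quad
\|\operatorname{tr}_2P\|_\infty\le\frac st,\quad
\|\operatorname{tr}_1P\|_\infty\le\frac rt,\quad
\|\widehat P\|_4^2\le\frac{d\sqrt\nu}{t^2}. \tag{9}
$$
This time use the splitting $p=(a_1,i_2,a_3)$, $q=(i_1,a_2,i_3)$ and the arrays
$$
\psi(a_1,i_2,a_3;k)=P_{ka_3,\,i_2a_1},\qquad
\varphi(i_1,a_2,i_3;b)=P_{i_1b,\,i_3a_2}.
$$

*Step 1: a lower bound for $|S|$.* Put $H=B^\Gamma P=(2I-B)P$ and $G=H^\Gamma$. Since $P$ commutes with $B$, the matrix $H$ is symmetric, and hence so is $G$.

We have $B_{i_3a_3,kc}=B^\Gamma_{i_3c,ka_3}$ and $B_{i_1a_1,jb}=B^\Gamma_{ja_1,i_1b}$. Therefore
$$
\sum_{k,a_3}B_{i_3a_3,\,kc}\,P_{ka_3,\,i_2a_1}=H_{i_3c,\,i_2a_1}=G_{i_2c,\,i_3a_1},
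$$
$$
\sum_{i_1,b}B_{i_1a_1,\,jb}\,P_{i_1b,\,i_3a_2}=H_{ja_1,\,i_3a_2}=G_{i_3a_1,\,ja_2}.
$$
Substitute these into (5) and sum over $i_3,a_1$. As in (8), we obtain $S=\operatorname{tr}(G^2B^\Gamma)$.

Let $D=\|G\|_2^2=\|H\|_2^2$. Then
$$
\langle G,B\rangle=\langle H,B^\Gamma\rangle=\operatorname{tr}\big((2I-B)^2P\big)=D .
$$
Let $\beta$ run over the $d$ eigenvalues of $B$. Since $\sum\beta=d$,
$$
\sum_\beta(\beta-2)^2=\sum_\beta\beta^2=2td .
$$
If $0\le\beta<t$, then $(\beta-2)^2\le(t-4)\beta+4$. Since $t\ge4$, the eigenvalues below $t$ contribute at most $(t-4)d+4d=td$ to the sum. Hence
$$
D=\sum_{\beta\ge t}(\beta-2)^2\ge td .
$$
Lemma 4 now gives
$$
|S|\ \ge\ D\Big(\frac Dd-2\Big)\ \ge\ td\,(t-2)\ \ge\ \frac{t^2d}{2}. \tag{10}
$$

*Step 2: upper bounds for the $Q_{uv}$.* We have $P=P^T=P^2$. So, up to the order of the two tensor factors,
$$
\rho_{12}=P,\qquad\sigma_{23}=P,\qquad\rho_{13}=\widehat P^{\,T}\widehat P,\qquad\sigma_{13}=\widehat P\,\widehat P^{\,T}.
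$$
By (9),
$$
\|\rho_{12}\|_2=\|\sigma_{23}\|_2\le\sqrt{d/t},\qquad
\|\rho_{13}\|_2=\|\sigma_{13}\|_2\le d\sqrt\nu/t^2 .
$$

Each partial trace of any $\rho_{uv}$ or $\sigma_{uv}$ is obtained by contracting two copies of $P$ along three of their four indices, in matching positions. Since $P=P^T=P^2$, the result is $\operatorname{tr}_2P$ when the free index belongs to $\mathbb R^r$, and $\operatorname{tr}_1P$ when it belongs to $\mathbb R^s$. So (9) gives
$$
m(\sigma_{12})\le\frac{\sqrt d}{t},\qquad m(\rho_{23})\le\frac{\sqrt d}{t},\qquad
m(\rho_{13})\le\frac rt,\qquad m(\sigma_{13})\le\frac st .
$$
Using Lemma 6(b) and $\min(r,s)\le\sqrt d$, we conclude that
$$
Q_{12}\le\frac{d^2\sqrt\nu}{t^{3/2}},\qquad Q_{23}\le\frac{d^2\sqrt\nu}{t^{3/2}},\qquad Q_{13}\le\frac{d^{5/2}\,\nu}{t^3}.
$$
Inserting these bounds and (10) into Lemma 5 proves the proposition. ∎

## 6. Proofs of the theorems

Put $\theta=9/13$. For nonzero subspaces $E\subseteq\mathbb R^r$ and $F\subseteq\mathbb R^s$, let $B_{E,F}$ be the compression of $B$ to $E\otimes F$. In orthonormal bases of $E$ and $F$, it is again an admissible matrix.

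Call $B$ *regular* if, for all such $E$ and $F$,
$$
\frac{\|B_{E,F}\|_2}{(\dim E\cdot\dim F)^\theta}\le\frac{\|B\|_2}{d^{\,\theta}}. \tag{11}
$$

**Lemma 9.** *If $B$ is regular, then $h\le2\lambda$.*

*Proof.* First let $W=U\otimes V$, where $U$ and $V$ are partial isometries of ranks $i$ and $a$. Each of $\Pi=W^TW$ and $\Pi'=WW^T$ is the orthogonal projection onto a subspace of the form $E\otimes F$ with $\dim E=i$ and $\dim F=a$. We have
$$
\|B^{1/2}WB^{1/2}\|_2^2=\langle W^TBW,\ \Pi B\Pi\rangle\le\|\Pi'B\Pi'\|_2\,\|\Pi B\Pi\|_2 .
$$
By (11), it follows that
$$
\|B^{1/2}WB^{1/2}\|_2\le\|B\|_2\,(ia/d)^\theta. \tag{12}
$$

Now let $U,V$ be arbitrary with $\|U\|_2=\|V\|_2=1$. Let $\xi_1\ge\dots\ge\xi_r$ be the singular values of $U$, and put $\xi_{r+1}=0$. The singular value decomposition gives
$$
U=\sum_i(\xi_i-\xi_{i+1})\,U_i,
$$
where $U_i$ is a partial isometry of rank $i$. Summation by parts and Cauchy–Schwarz give
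$$
\sum_i(\xi_i-\xi_{i+1})\,i^\theta=\sum_i\xi_i\int_{i-1}^i\theta x^{\theta-1}dx
\le\Big(\int_0^r\theta^2x^{2\theta-2}dx\Big)^{1/2}=\sqrt{\tfrac{81}{65}}\;r^{\theta-1/2}.
$$
Decompose $V$ in the same way. The triangle inequality and (12) yield
$$
\|B^{1/2}(U\otimes V)B^{1/2}\|_2\le\tfrac{81}{65}\,\|B\|_2\,d^{-1/2}=\tfrac{81}{65}\sqrt\lambda .
$$
Finally, $(81/65)^2<2$. ∎

**Proof of Theorem 2.** We must show that $\|B\|_2/d^{\,\theta}\le2$. By compactness of the Grassmannians, some pair $E,F$ maximizes the left side of (11). The corresponding compression is regular, and its ratio is at least that of $B$. It therefore suffices to treat regular $B$.

Suppose that $B$ is regular and $\lambda>4d^{5/13}$. Since $\|B\|_2\le\operatorname{tr}B=d$, we have $\lambda\le d$. Thus $\lambda>4\lambda^{5/13}$, and so $\lambda>4^{13/8}>8$.

Put $t=\lambda/2>4$. Proposition 7 and Lemma 9 give
$$
\nu\le3+\sqrt{12t}\le5\sqrt t .
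$$
Substitute this into Proposition 8 and multiply by $4/t^4$. Since $8\sqrt5<18$, we get
$$
1\le18\,d^2\,t^{-21/4}+20\,d^{5/2}\,t^{-13/2}. \tag{13}
$$

Our assumption says that $d<(t/2)^{13/5}$. Since $t/2>1$ and $26/5<21/4$, it implies
$$
d^2<(t/2)^{21/4},\qquad d^{5/2}<(t/2)^{13/2}.
$$
So the right side of (13) is less than
$$
18\cdot2^{-21/4}+20\cdot2^{-13/2}<\frac{18}{32}+\frac{20}{64}<1 .
$$
This is a contradiction. ∎

**Proof of Theorem 1.** Given a real formula (1), write $f_z(x,y)=\langle\ell_z,x\otimes y\rangle$, and put $B=\sum_{z=1}^N\ell_z\ell_z^T$. Then $B$ is admissible and has rank at most $N$. By (4), Cauchy–Schwarz and Theorem 2,
$$
d^2=(\operatorname{tr}B)^2\le N\operatorname{tr}B^2\le4Nd^{18/13}.
$$
Hence $N\ge\frac14d^{8/13}$. ∎

## 7. Remarks

1. Theorem 1 holds over every formally real field. A formula over such a field is also a formula over its real closure. By Tarski's transfer principle, a formula of the same size then exists over $\mathbb R$.

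2. The proof depends on $B\succeq0$, so it does not apply over $\mathbb C$. There, a lower bound $n^{1+\varepsilon}$ would imply an exponential lower bound for noncommutative circuits computing the permanent [4], and Hrubeš [3] has shown that $N_{\mathbb C}(n)=O(n^{1.62})$. Zhang and Zhu [10] showed that the real and complex problems differ, since $N_{\mathbb C}(12)<N_{\mathbb R}(12)$.

3. We do not claim that the exponent is optimal. The exact order of growth of $N_{\mathbb R}(n)$, between $n^{16/13}$ and $n^2/\log n$, remains open.
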